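\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\sn}{\par\smallskip\noindent}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\RV}{\operatorname{RV}}
\newcommand{\rv}{\operatorname{rv}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\sep}{^{\rm sep}}
\newcommand{\perf}{^{1/p^\infty}}

\begin{document}
\title{The model theory of henselian semitame fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the Ax--Kochen--Ershov Principles for tame fields to a class
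which contains all perfect henselian fields of equal characteristic and
all perfectoid fields. The principles hold in every characteristic and
over every subfield. They are relative to the absolute Galois group, its
ramification filtration, and its action on the leading terms of the
algebraic closure. For tame fields, they yield a criterion for elementary
equivalence in mixed characteristic and a relative quantifier
elimination. We also deduce that the valued fields $\F_p((t))\perf$,
$\Q_p(p\perf)$, $\Q_p(\zeta_{p^\infty})$ and $\Q_p^{\rm ab}$ are
decidable.
\end{abstract}
\maketitle

\section{Introduction}
Valuations are written additively and are all denoted by $v$. A valued
field $K$ has value group $vK$, residue field $Kv$, valuation ring $\cO_K$
and valuation ideal $\cM_K$. We fix an extension of $v$ to the algebraic
closure $\tilde K$ and put $G_K=\Aut(\tilde K|K)$. Value group and residue
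field are combined in the group of \textbf{leading terms}
$\RV(K)=K^\times/(1+\cM_K)$, which fits into an exact sequence
\[
1\longrightarrow (Kv)^\times\longrightarrow\RV(K)\longrightarrow vK
\longrightarrow 0\;.
\]
The class of $a$ in $\RV(K)$ is $\rv a$. For a valuation preserving
automorphism $g$ and $a\ne0$ we set
\[
\delta_g(a)\>=\>v\left(\frac{ga}{a}-1\right)\>\geq\>0\;.
\]

A henselian field $K$ is \textbf{tame} if it is perfect and the
ramification group of $\tilde K|K$ is trivial. Kuhlmann
\cite[Theorem 1.4]{K1} proved three Ax--Kochen--Ershov (AKE) Principles
for tame fields. An extension of tame fields is elementary, or
existentially closed, as soon as the extensions of value groups and
residue fields are. Further, two tame fields \emph{of equal
characteristic} are elementarily equivalent as soon as their value groups
and residue fields are.

We will remove the condition on the characteristic, allow parameters from
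any subfield, and admit fields with defect. Call $K$ \textbf{semitame} if
it is perfect and henselian and, in case $Kv$ has characteristic $p>0$,
the group $vK$ is $p$-divisible and the Frobenius is surjective on
$\cO_K/p\cO_K$. (The name is from \cite{KR}; we build ``perfect and
henselian'' into it.) This elementary class contains every perfect
henselian field of equal characteristic, every perfectoid field and, by
\cite{KR}, every tame field.

Here is the earlier work closest to ours.
\sn
a) In mixed characteristic, the theory of a tame field is not determined
by value group and residue field \cite{AK}, not even together with the
value of $p$ and the algebraic part \cite{KD}. Lisinski \cite{L} has
positive results under hypotheses on the algebraic part.
\sn
b) Kuhlmann's principles were extended to separably tame fields in
\cite{KP} and \cite{A}. Anscombe and Boissonneau \cite{AB} proved a
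relative quantifier elimination for tame fields with finite residue field.
\sn
c) Jahnke and Kartas \cite{JK} proved AKE Principles for perfectoid and
related fields in which a ring $\cO_K/\pi\cO_K$ replaces the residue
field. Jahnke, Ketelsen and Vermeulen \cite{JKV} reduced the theory of a
henselian field of mixed characteristic with semiperfect $\cO_K/p\cO_K$ to
those of $(vK,vp)$ and of an expansion of the ring $\cO_K/p\cO_K$.

\smallskip
The rings in c) still carry the defect, and these reductions do not
determine their theories. Kuhlmann's survey \cite{K3} asks for a model
theory of deeply ramified fields and of perfect henselian fields that
reaches the residue field (Problems 5 and 7). It also asks whether the
basic examples are decidable (Problem 3), and whether tame fields admit
quantifier elimination in a suitable language (Problem 1).

We show that the missing invariant is the Galois group. The
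\textbf{Galois structure} $\cS(K)$ of a semitame field $K$ has two sorts
for each $n\geq1$. One consists of the pairs $(N,\tau)$, where $N|K$ is a
Galois extension of degree $\leq n$ in $\tilde K$ and $\tau\in\Gal(N|K)$.
The other is the union of the groups $\RV(N)$ for these $N$. For all
choices of sorts, it has the following relations:
\begin{itemize}
\item[(S1)] $\xi\eta=\zeta$; \ $v\xi\leq v\eta$; \
``$\xi,\eta,\zeta\in(\tilde Kv)^\times$ and $\xi+\eta=\zeta$'';
\item[(S2)] ``$N'\subseteq N$ and $\tau|_{N'}=\tau'$''; \
``$N=N'=N''$ and $\tau\tau'=\tau''$'';
\item[(S3)] ``$\xi\in\RV(N)$ and $\tau\xi=\eta$'';
\item[(S4)] ``$\delta_\tau(b)\leq v\xi$ for some $b\in N^\times$''.
\end{itemize}
The only addition present in $\cS(K)$ is that of the residue field. The
relation (S4) records the ramification filtration. For a subfield $A$ of
$K$, we obtain $\cS_A(K)$ by adding the unary predicates ``$\xi=\rv a$''
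and ``$a\in N$ and $\tau a=b$'' for all $a,b\in\tilde A^\times$. Our main
theorem is:

\begin{theorem}\label{main}
Take semitame fields $K$ and $L$ of any characteristic.
\sn
a) Let $A$ be any common valued subfield. Then $K\equiv_AL$ if and only if
the algebraic closures of $A$ in $\tilde K$ and $\tilde L$ can be
identified, as valued fields over $A$, in such a way that
$\cS_A(K)\equiv\cS_A(L)$.
\sn
b) Let $K$ be a relatively algebraically closed valued subfield of $L$.
Then $K\prec L$ if and only if the natural map $\cS(K)\to\cS(L)$ is
elementary. If this map is an existentially closed embedding, then
$K\prec_\exists L$.
\end{theorem}

For tame fields the side condition can be stated in terms of value groups
and residue fields. Take a subfield $A$ of $K$ and a finite Galois
extension $B|A$. Then $K\otimes_AB$ is a product of finite extensions of
$K$, and we let $R_B(K)$ be the product of their residue fields. We view
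it as a ring with function symbols for the elements of $\Gal(B|A)$, and
with constants for the residues of those elements of $B$ that are integral
over $\cO_A$.

\begin{theorem}\label{tame}
Take tame fields $K$ and $L$ with any common valued subfield $A$. Then
$K\equiv_AL$ if and only if $vK\equiv_{vA}vL$ and $R_B(K)\equiv R_B(L)$
for every finite Galois extension $B|A$.
\end{theorem}

If $A$ is a trivially valued prime field, then $R_B(K)=Kv\otimes_AB$, and
this is Kuhlmann's theorem. For $A=\Q$ it settles the case of mixed
characteristic. Letting $A$ vary gives a relative quantifier elimination
(Corollary~\ref{qe}).

At the other extreme are the fields whose ramification group is as free as
possible. They again satisfy an AKE Principle relative to the pure value
group and residue field (Theorem~\ref{free}), which leads to:

\begin{theorem}\label{dec}
a) Take perfect fields $k$ and $\ell$ of characteristic $p>0$. If
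$k\equiv\ell$, then $k((t))\perf\equiv\ell((t))\perf$ in the language of
valued fields with a constant for $t$. If $k$ is decidable, then
$k((t))\perf$ is decidable in this language.
\sn
b) The valued fields $\Q_p(p\perf)$, $\Q_p(\zeta_{p^\infty})$ and
$\Q_p^{\rm ab}$ are decidable.
\end{theorem}

Perfectness is essential for our method. We prove nothing about the theory
of $\F_p((t))$ itself.

The proofs use the same two structure theorems as \cite{K1}, but only over
algebraically closed ground fields. We write $F^h$ for the henselization
and $F^i$ for the absolute inertia field of $F$. The first theorem is due
to Knaf and Kuhlmann \cite[Theorem 3.4]{KK}, and the second to Kuhlmann
\cite{K2}; see \cite[Theorems 1.9 and 1.10]{K1}.

\begin{theorem}\label{abh}
Let $F|C$ be a valued function field without transcendence defect, with
$C$ algebraically closed. Then there is a transcendence basis
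$z=(x_1,\dots,x_r,y_1,\dots,y_s)$ such that $F\subseteq C(z)^i$, the
values $vx_i$ are rationally independent over $vC$, and the $y_j$ are
units whose residues are algebraically independent over $Cv$.
\end{theorem}

\begin{theorem}\label{hr}
Let $F|C$ be an immediate function field of transcendence degree $1$, with
$C$ algebraically closed. Then $F^h=C(x)^h$ for some $x\in F$.
\end{theorem}

The plan of embedding algebraic closures equivariantly is taken from the
theory of pseudo algebraically closed fields \cite[Chapter 20]{FJ}, and
the coding of a profinite group by (S2) is that of \cite{CDM}. To carry
the plan out we prove a fixed point theorem for wild Galois actions on
open polydiscs (Proposition~\ref{fix}). Its predecessors are the results
of Ducros \cite{D} on tame actions, and those of Coates and Greenberg
\cite{CG} on formal groups and of Temkin \cite{T} on discs over deeply
ramified fields. From \cite{JK} we take the idea that in a saturated
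deeply ramified field, wild extensions become tame for a coarsening.

\section{Valuation theoretical preliminaries}
\subsection{Ramification groups}\label{ram}
An \textbf{embedding} $\RV(K)\to\RV(L)$ is a group homomorphism which
induces a field embedding $Kv\to Lv$ and an embedding $vK\to vL$ of
ordered groups. Isomorphisms and automorphisms are understood accordingly.

Let $K$ be henselian and $\fp$ a prime ideal of $\cO=\cO_{\tilde K}$. The
ramification group of the coarsening with valuation ring $\cO_\fp$ is
\[
P_\fp=\{g\in G_K\mid ga/a-1\in\fp\mbox{ for all }a\in\tilde K^\times\}\;.
\]
We write $P_K$ for $P_{\cM_{\tilde K}}$. This is the kernel of the action
of $G_K$ on $\RV(\tilde K)$. For a field $A$ that is not henselian, $P_A$
means $P_{A^h}$.

We use the following facts of ramification theory \cite[Chapter 5]{EP}.
The group $P_\fp$ is trivial if $\cO/\fp$ has characteristic $0$, and
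pro-$p$ if it has characteristic $p$. Its image in $\Gal(N|K)$ consists of
the $\tau$ with $\tau a/a-1\in\fp$ for all $a\in N^\times$. The group
$G_K$ maps onto $\Aut(\tilde Kv|Kv)$, and the kernel maps onto
$\operatorname{Hom}(v\tilde K/vK,(\tilde Kv)^\times)$.

\begin{lemma}\label{rv}
If $K$ is henselian, then $G_K/P_K=\Aut(\RV(\tilde K)|\RV(K))$. If $K$ is
semitame and $N|K$ is algebraic, then $\RV(N)$ is the fixed group of $G_N$
in $\RV(\tilde K)$.
\end{lemma}
\begin{proof}
The automorphisms over $\RV(K)$ that fix $\tilde Kv$ are the maps
$\xi\mapsto\chi(v\xi)\xi$, where $\chi$ is a homomorphism
$v\tilde K/vK\to(\tilde Kv)^\times$. This gives the first assertion.

The orders of the elements of $v\tilde K/vN$ are prime to the residue
characteristic exponent. So if $\xi$ is fixed by $G_N$, then $v\xi\in vN$,
and we may assume that $v\xi=0$. Then $\xi\in Nv$ because $Nv$ is perfect.
\end{proof}

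\subsection{Charts}
A local homomorphism $R\to T$ of local rings is \textbf{local-\'etale} if
$T$ is a localization of an \'etale $R$-algebra. We need these standard
facts, for which see \cite{Ra}.
\begin{itemize}
\item[(E1)] Such a $T$ is a localization of some $R[Z]/(\varphi)$, with
$\varphi$ monic and $\varphi'(Z)\in T^\times$. If $R$ is a normal domain,
then so is $T$. If $R$ is a valuation ring, then so is $T$, with the same
value group.
\item[(E2)] A local homomorphism from $R$ to a local ring $R'$ has at most
one local extension to $T$ inducing a given compatible embedding of
residue fields. It has exactly one if $R'$ is henselian.
\item[(E3)] If $F|F_0$ is finite and $F\subseteq F_0^i$, then $\cO_F$ is
local-\'etale over $\cO_{F_0}$.
\end{itemize}

Let $\cO$ be a valuation ring of an algebraically closed field, with
maximal ideal $\cM$. A \textbf{chart} over $\cO$ with \textbf{coordinates}
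$X=(X_1,\dots,X_n)$ is a ring $S$ that is local-\'etale over
$\cO[X]_{(\cM,X)}$. Its maximal ideal is denoted by $\fm_S$. A
\textbf{point} of $S$ is a local $\cO$-algebra homomorphism $s:S\to\cO$.
By (E2), the map $s\mapsto sX$ is a bijection from the points onto
$\cM^n$, and the same holds modulo every ideal contained in $\cM$. The
kernel of $s$ is generated by the $X_i-sX_i$. A polynomial is called
\textbf{primitive} if it lies in $\cO[X]\setminus\cM[X]$.

\begin{lemma}\label{content}
Every nonzero element of a chart $S$ has the form $\mu f$ with
$\mu\in\cO$ and $f\in S\setminus\cM S$. The ideal $\cM S$ is prime, and
every $f\in S\setminus\cM S$ divides a primitive polynomial in $S$.
\end{lemma}
\begin{proof}
Let $\Pi$ be the set of primitive polynomials. Then $W=\Pi^{-1}\cO[X]$ is
the Gauss valuation ring, and its primes are the $\fp W$ for the primes
$\fp$ of $\cO$. By (E1), $S/\fp S$ is a domain algebraic over
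$(\cO/\fp)[X]$. So the only prime of $\Pi^{-1}S$ above $\fp W$ is the one
generated by $\fp$. Hence $\Pi^{-1}S=S_{\cM S}$, which proves the last
assertion.

By (E1), $\Pi^{-1}S$ is a valuation ring with the value group of $\cO$.
Given $0\neq h\in S$, choose $\mu\in\cO$ such that $h/\mu$ is a unit in
it. Then $Qh\in\mu S$ for some $Q\in\Pi$. As $Q$ is not a zero divisor in
$(\cO/\mu\cO)[X]$, it is not one in the flat algebra $S/\mu S$. Thus
$h/\mu\in S$.
\end{proof}

\section{The algebra of semitame fields}
\subsection{Ramification ideals}
Every algebraic extension of a semitame field is semitame \cite{KR}. The
residue field of any coarsening of its valuation is perfect: it either has
characteristic $0$ or is the fraction field of a quotient of $\cO/p\cO$.
Apart from this, we need only the following property. It is a form of the
independence of the defect studied in \cite{KR}.

\begin{lemma}\label{half}
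Take a finite Galois extension $N$ of a semitame field $K$, an element
$\tau\in\Gal(N|K)$ and $a\in N^\times$. Then there is $b\in N^\times$ with
$2\delta_\tau(b)\leq\delta_\tau(a)$.
\end{lemma}
\begin{proof}
We may assume that $0<\delta_\tau(a)<\infty$, so $\tau\neq1$. In residue
characteristic $0$ the ramification group is trivial, so some $b$ has
$\delta_\tau(b)=0$. In characteristic $p$, take $b=a^{1/p}$.

In mixed characteristic, suppose that $\varepsilon=\delta_\tau(a)/2$ is a
lower bound for $\delta_\tau$. As $\tau$ does not lie in the ramification
group of a coarsening of residue characteristic $0$, we have
$\varepsilon\leq m\,vp$ for some $m\geq1$. Put
$\eta=\min\{\varepsilon,vp\}$, and let $\beta\geq\varepsilon$ be any lower
bound for $\delta_\tau$. Since $N$ is semitame, each element of
$N^\times$ has the form $b^p(1+py)$ with $y\in\cO_N$. We have
\[
\delta_\tau(b^p)\geq\min\{p\beta,\beta+vp\}\quad\mbox{and}\quad
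\delta_\tau(1+py)\geq\beta+vp\;.
\]
So $\beta+\eta$ is a lower bound too. By induction,
$\delta_\tau(a)\geq\varepsilon+(m+1)\eta>2\varepsilon$, a contradiction.
\end{proof}

\subsection{A fixed point theorem}
The finite Galois extensions of a henselian field $L$ of a given degree
are uniformly interpretable in $L$, with their valuations and
automorphisms. In particular, they are as saturated as $L$ is.

\begin{proposition}\label{fix}
Take an $\aleph_1$-saturated semitame field $L$, and put $G=G_L$ and
$\cO=\cO_{\tilde L}$. Let $S$ be a chart over $\cO$ on which $G$ acts by
ring automorphisms extending its action on $\cO$. Assume that the
coordinates $X_1,\dots,X_n$ have open stabilizers, and let $s_0$ be the
point with $s_0X=0$. Assume further:
\begin{itemize}
\item[$(*)$] if $\fq$ is a prime of $\cO$ and $s_0$ is not $G$-equivariant
modulo $\fq$, then $gX_i-X_i\in\fq S$ for all $g\in P_\fq$ and all $i$.
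\end{itemize}
Then $S$ has a $G$-equivariant point.
\end{proposition}
\begin{proof}
Choose a finite Galois extension $N|L$ such that $G_N$ fixes all $X_i$.
For $g\in G$, let $I_g$ be the ideal of $\cO$ generated by the elements
$ga/a-1$ with $a\in N^\times$. There are finitely many such ideals, and
$I_1=0$. By Lemma~\ref{half} we have $I_g=I_g^2$, so $I_g$ is prime or
equal to $\cO$.

Consider points $s$ with $sX\in N^n$. For such a point there are only
finitely many differences $s(gX_i)-g(sX_i)$. Let $d_s\in\cM_{\tilde L}$
generate the ideal they span. Comparing the points $s$ and $g^{-1}sg$, we
see that $s$ is equivariant modulo an ideal if and only if this ideal
contains $d_s$.

Suppose that $0\ne d_s\in d_{s_0}\cO$. We will find another such point
$s'$ and an ideal $I_h$ which contains $d_{s'}$ but not $d_s$. Then
$d_{s'}\in d_s\cO$, so the step can be repeated. Starting from $s_0$, we
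reach $d_s=0$ after finitely many steps, which proves the proposition.

\sn
\emph{Choice of two primes.} Let $\fp$ be the radical of $d_s\cO$, and let
$\fq=I_h$ be the largest of the ideals $I_g$ contained in $\fp$. We claim
that $d_s\notin\fq$. Otherwise $\delta_h(a)\leq vd_s$ for some
$a\in N^\times$. By Lemma~\ref{half} and saturation, there is then
$b\in N^\times$ with $m\delta_h(b)<vd_s$ for all $m\geq1$. So $hb/b-1$
lies in $\fq$ but not in $\fp$, which is absurd.

It follows that $d_{s_0}\notin\fq$, so $(*)$ applies to $\fq$. By the
choice of $\fq$ and Section~\ref{ram},
\[
H:=\{g\in G\mid I_g\subseteq\fp\}=\{g\in G\mid I_g\subseteq\fq\}
=G_NP_\fq\;.
\]

\sn
\emph{An equivariant point modulo $\fq$.} The prime
$\mathfrak P=s^{-1}(\fp)$ is $G$-stable because $d_s\in\fp$. Put
\[
R=\cO_\fp/\fq\,,\qquad T=S_{\mathfrak P}/\fq S_{\mathfrak P}\,,\qquad
f_i=X_i-sX_i\;.
\]
The ring $R$ is a henselian valuation ring; let $\kappa$ be its residue
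field. The ring $T$ is local-\'etale over $R[f]_{(\fp,f)}$, with the same
residue field. Hence the $f_i$ form a basis of the $\kappa$-vector space
$V=\fm_T/(\fm_T^2+\fp T)$.

By $(*)$, the group $H$ fixes the image of each $f_i$ in $T$. Also, $ga/a$
has image $1$ in $T$ for $g\in H$ and $a\in N^\times$. So for
$a\in N^\times$ the finite sum
\[
u_{a,i}=\sum_{gH\in G/H}\frac{ga}{a}\,gf_i\ \in\ \fm_T
\]
is well defined. It satisfies $g\,u_{a,i}=(a/ga)\,u_{a,i}$ for all
$g\in G$.

The $u_{a,i}$ span $V$. Indeed, let $\lambda$ be a linear form on $V$
which vanishes on all of them. Let $\chi_g:N^\times\to\kappa^\times$ be
the character $a\mapsto ga/a\bmod\fp$. Then
$\sum_{gH}\lambda(gf_i)\chi_g=0$ for each $i$. By the first description of
$H$, distinct cosets give distinct characters. Linear independence of
characters yields $\lambda(f_i)=0$ for all $i$, so $\lambda=0$.

Choose a basis $u_1,\dots,u_n$ of $V$ among the $u_{a,i}$. By the Jacobian
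criterion, $T/(u_1,\dots,u_n)$ is local-\'etale over $R$ with residue
field $\kappa$. So it equals $R$. As the ideal $(u_1,\dots,u_n)$ is
$G$-stable, we obtain an equivariant homomorphism $\bar s:S\to R$. It is
congruent to $s$ modulo $\fp\cO_\fp=\fp$, and is therefore a local
homomorphism into $\cO/\fq$.

\sn
\emph{Lifting.} The elements $\bar sX_i$ are fixed by $G_N$. The residue
field of $\cO_\fq\cap N$ is perfect, so it is the fixed field of $G_N$ in
the residue field of $\cO_\fq$. Hence the $\bar sX_i$ lift to $\cM_N$. The
point $s'$ with these coordinates reduces to $\bar s$ modulo $\fq$. Thus
$d_{s'}\in\fq=I_h$, as required.
\end{proof}

\section{Model theoretic preliminaries}\label{mt}
Let $K^*$ be an ultrapower of a semitame field $K$. Its Galois extensions
of degree $\leq n$ are the ultraproducts of such extensions of $K$, and
likewise for their Galois groups and leading terms. Hence $\cS_A(K^*)$ is
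the ultrapower of $\cS_A(K)$, formed sort by sort. By the Keisler--Shelah
Theorem, elementarily equivalent structures have isomorphic ultrapowers. A
further ultrapower makes them $\aleph_1$-saturated.

Since $G_K$ is the inverse limit of the groups $\Gal(N|K)$,
Lemma~\ref{rv} shows that an isomorphism $\cS(K)\to\cS(L)$ amounts to a
pair of isomorphisms
\[
\pi:G_K\to G_L\,,\qquad\theta:\RV(\tilde K)\to\RV(\tilde L)
\]
which preserves (S4) and satisfies $\theta(g\xi)=\pi(g)\theta(\xi)$. It
respects the predicates of $\cS_A$ if and only if $\theta$ is the identity
on $\RV(\tilde A)$ and $\pi(g)|_{\tilde A}=g|_{\tilde A}$ for all $g$.

The following well known argument passes from value groups and residue
fields to leading terms.

\begin{lemma}\label{split}
Take valued fields $K$ and $L$, isomorphisms $\sigma:Kv\to Lv$ and
$\rho:vK\to vL$, and a subgroup $U$ of $\RV(K)$ containing $(Kv)^\times$.
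Let $\theta_0:U\to\RV(L)$ be a homomorphism which extends $\sigma$ and
agrees with $\rho$ on values. Assume either that $L$ is
$\aleph_1$-saturated and $vK/vU$ is torsion free, or that $Lv$ is
algebraically closed. Then $\theta_0$ extends to an isomorphism
$\RV(K)\to\RV(L)$ which induces $\rho$.
\end{lemma}
\begin{proof}
In the first case $(Lv)^\times$ is $\aleph_1$-saturated, hence pure
injective, and $U$ is pure in $\RV(K)$. In the second case $(Lv)^\times$
is injective. In both cases there is a retraction
$r:\RV(L)\to(Lv)^\times$, and $r\theta_0$ extends to a homomorphism $r'$
on $\RV(K)$. Identify $\RV(L)$ with $(Lv)^\times\times vL$ by means of
$(r,v)$. Then $\xi\mapsto(r'\xi,\rho v\xi)$ is the required isomorphism.
\end{proof}

\section{The Equivariant Embedding Property}
In this section, $L$ is a semitame field, $G=G_L$, $\cO=\cO_{\tilde L}$
and $\cM=\cM_{\tilde L}$.

\begin{theorem}\label{emb}
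Take a $G$-stable algebraically closed subfield $C$ of $\tilde L$ and an
algebraically closed valued extension $E$ of $C$. Let $G$ act on $E$ by
valuation preserving automorphisms, with open stabilizers, extending its
action on $C$. Let $\theta:\RV(E)\to\RV(\tilde L)$ be an equivariant
embedding over $\RV(C)$, and $\rho$ the induced embedding of value groups.
Assume that $L$ is $|E|^+$-saturated and that
\begin{equation}\label{R}
\forall g\in G\ \ \forall a\in E^\times\ \ \exists b\in\tilde L^\times:
\quad\delta_g(b)\leq\rho\,\delta_g(a)\;.
\end{equation}
Then there is an equivariant embedding $E\to\tilde L$ of valued fields
over $C$ which induces $\theta$.
\end{theorem}

Condition (\ref{R}) is necessary, as we can take $b$ to be the image of
$a$. We will use it in the following form, where $v\fq$ is the set of
values of the elements of a prime $\fq$, including $\infty$:
\begin{equation}\label{R'}
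g\in P_\fq\ \Longrightarrow\ \rho\,\delta_g(a)\in v\fq
\quad\mbox{for all }a\in E^\times.
\end{equation}

We keep the hypotheses of the theorem. Take a finite $G$-stable set
$Y\subset E^\times$ and put $F=C(Y)$. We call $Y$ \textbf{realizable} if
there is an equivariant $C$-algebra homomorphism $s:C[Y]\to\tilde L$ with
$sa\neq0$ and $\rv sa=\theta(\rv a)$ for all $a\in Y$.

\begin{lemma}[Embedding Lemma I]\label{e1}
If $F|C$ has no transcendence defect, then $Y$ is realizable.
\end{lemma}
\begin{proof}
We begin as in \cite[Section 5.2]{K1}, ignoring the action of $G$. Take
$z=(z_1,\dots,z_n)$ from Theorem~\ref{abh}, and choose $z_i'\in\tilde L$
with $\rv z_i'=\theta(\rv z_i)$. The value of a polynomial over $C$ in
$z$, or in $z'$, is the least value of its monomials
\cite[Lemma 2.2]{K1}. Hence $z\mapsto z'$ defines an embedding $\iota$ of
the valued field $C(z)$. It induces $\theta$, because $\RV(C(z))$ is
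generated by $\RV(C)$, the $\rv x_i$ and the nonzero elements of
$Cv(y_1v,\dots,y_sv)$. By (E3) and (E2), $\iota$ extends to $F$ so that it
agrees with $\theta$ on $Fv$. As $vF=vC(z)$, it induces $\theta$ on
$\RV(F)$.

Let $G$ act diagonally on the fraction field $\Omega$ of the domain
$\tilde L\otimes_CF$. Inside $\Omega$, put
\[
X_i=z_i/z_i'-1\,,\qquad S_0=\cO[X]_{(\cM,X)}\;.
\]
For nonzero $a\in C[z]$, the quotient $a/\iota a$ is a polynomial in
$\cO[X]$ with constant term $1$. So $\cO_{C(z)}\subseteq S_0$. By (E3),
$S_0\otimes_{\cO_{C(z)}}\cO_F$ is a localization of an \'etale
$S_0$-algebra. Being flat over $S_0$, it embeds in
$\tilde L(z)\otimes_{C(z)}F=\Omega$. The assignments $X\mapsto0$ and
$\iota$ define a homomorphism $s_0$ from this ring to $\cO$. Its
localization $S$ at $s_0^{-1}(\cM)$ is a chart. Since
$F^\times=C(z)^\times\cO_F^\times$, we have
\begin{equation}\label{unit}
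a/\iota a\in1+\fm_S\quad\mbox{for all }a\in F^\times.
\end{equation}

For $g\in G$, (\ref{unit}) and the equivariance of $\theta$ give
\[
1+gX_i=\frac{gz_i}{\iota(gz_i)}\cdot\frac{\iota(gz_i)}{gz_i'}\in1+\fm_S\;.
\]
So $g$ maps the ring $\cO[X,\cO_F]$ into $S$. On this ring, $g$ commutes
with the residue map $S\to\tilde Lv$, since it does so on $\cO$, on the
$X_i$ and on $\cO_F$. As $S$ is the localization of this ring at the
kernel of the residue map, it follows that $gS\subseteq S$. Thus $G$ acts
on $S$.

Let $\fq$ be a prime of $\cO$ and $g\in P_\fq$. Then
$gz_i'/z_i'\in1+\fq$. By (\ref{R'}) and (\ref{unit}), also
$gz_i/z_i\in1+\fq S$. Hence $gX_i-X_i\in\fq S$. Proposition~\ref{fix} now
gives an equivariant point $s$ of $S$. It extends to the ring
$\tilde L\cdot S$, which contains $F$. By (\ref{unit}), we have
$\rv sa=\rv\iota a=\theta(\rv a)$ for all $a\in F^\times$.
\end{proof}

\begin{lemma}[Embedding Lemma II]\label{e2}
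If $F|C$ is immediate of transcendence degree $1$, then $Y$ is realizable.
\end{lemma}
\begin{proof}
\emph{A chain of charts.} Take $x$ from Theorem~\ref{hr}. As $F|C$ is
immediate, the set $\Lambda=\{v(x-c)\mid c\in C\}$ has no largest element.
For $\gamma\in\Lambda$, choose $c,r\in C$ with $v(x-c)>\gamma=vr$, and put
$X_\gamma=(x-c)/r$. The rings
$T^0_\gamma=\cO_C[X_\gamma]_{(\cM_C,X_\gamma)}$ increase with $\gamma$ and
are dominated by $\cO_F$. If $c'\in C$ and $v(x-c')\leq\gamma$, then
$x-c'$ lies in $C^\times(T^0_\gamma)^\times$. Since $C$ is algebraically
closed, the union of the $T^0_\gamma$ is therefore $\cO_{C(x)}$.

By (E3) and (E1), $\cO_F$ is a localization of $\cO_{C(x)}[\zeta]$, where
$\zeta$ is a root of a monic polynomial $\varphi$ over $\cO_{C(x)}$ with
$v\varphi'(\zeta)=0$. We consider only those $\gamma$ for which
$T^0_\gamma$ contains the coefficients of $\varphi$. Let $T_\gamma$ be the
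localization of $T^0_\gamma[\zeta]$ at the center of $v$. By (E1), the
corresponding localization of $T^0_\gamma[Z]/(\varphi)$ is a domain
algebraic over $T^0_\gamma$, so it is isomorphic to $T_\gamma$. Thus the
$T_\gamma$ are charts over $\cO_C$, and their union is $\cO_F$.

Write each $a\in Y$ as $c_a(1+m_a)$ with $c_a\in C$ and $vm_a>0$. Choose
$\gamma_0$ such that $T_{\gamma_0}$ contains all $m_a$. Each $T_\gamma$ is
essentially of finite type over $\cO_C$ and has finitely many conjugates
under $G$. So there are $\gamma\geq\gamma_1\geq\gamma_0$ such that
\[
T_{\gamma_0}\subseteq gT_{\gamma_1}\subseteq T_\gamma
\quad\mbox{for all }g\in G\;.
\]
Put $T=T_\gamma$, $X=X_\gamma=(x-c)/r$ and $T_C=C\cdot T$.

\sn
\emph{The chart $T$ is $G$-stable.} Let $e:T_C\to C$ extend the point
$X\mapsto0$. Its kernel is generated by $x-c$. Take $g\in G$ and put
$y=gx\in T_C$. The image $T'$ of $T$ in $T_C/(y-ey)$ is a local ring. The
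quotient map and $e$ induce two local $\cO_C$-algebra homomorphisms from
the chart $gT_{\gamma_1}$ to $T'$. They agree on its coordinate
$gX_{\gamma_1}$, which is a linear polynomial in $y$. By (E2) they are
equal. In particular they agree on $X_{\gamma_0}$, which shows that
$x-c\in(y-ey)T_C$.

Thus $(y-ey)/(x-c)$ is a unit of $T_C$. By Lemma~\ref{content} we have
$T_C^\times=C^\times T^\times$, so
\[
y-ey=\lambda u\,(x-c)\quad\mbox{with }\lambda\in C^\times,\ u\in T^\times.
\]
The derivation $d/dX$ preserves $T$, and $dy/dx=\lambda(u+X\,du/dX)$.
Hence $v\lambda=v(d(gx)/dx)$. By the chain rule, $g\mapsto v(d(gx)/dx)$ is
a homomorphism from $G$ to $vC$. Its image is finite, hence zero. So
$v\lambda=0$. In the equation
\[
gX=\frac{\lambda r}{gr}\,uX+\frac{ey-gc}{gr}\;,
\]
the left hand side and the first summand have positive value. So the
second summand lies in $\cM_C$, and $gX\in T$. As also $g\zeta\in T$, we
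obtain $gT\subseteq T$.

\sn
\emph{Choice of the origin.} By Lemma~\ref{content}, each of the finitely
many nonzero differences $gX-X$ has the form $\mu_gf_g$, where
$\mu_g\in\cO_C$ and $f_g\in T$ divides a primitive polynomial. Such a
polynomial is a unit of $T$ times a product of factors $X-\alpha$ with
$\alpha\in\cM_C$. Hence there are $\alpha\in\cM_C$ and $m\geq1$ such that
$X'=X-\alpha$ satisfies $vf_g\leq m\,vX'$ for all these $g$.

Let $S$ be the localization of $\cO\otimes_{\cO_C}T$ at the ideal
generated by $\cM$ and $\fm_T$. It is a chart over $\cO$ with coordinate
$X'$, and $G$ acts on it diagonally. We check $(*)$ for the point $s_0$
with $s_0X'=0$. From $gX'-s_0(gX')\in X'T$ and $v(gX')=vX'$ we get
$v\,s_0(gX')\geq vX'$. So if $s_0$ is not equivariant modulo the prime
$\fq$, then $vX'\notin v\fq$, and hence $vf_g\notin v\fq$. For
$g\in P_\fq$ with $gX\neq X$, (\ref{R'}) gives $v(\mu_gf_g)\in v\fq$, so
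$\mu_g\in\fq$. As also $g\alpha-\alpha\in\fq$ for all $g\in P_\fq$, we
conclude that $gX'-X'\in\fq S$.

By Proposition~\ref{fix}, $S$ has an equivariant point. It induces an
equivariant $C$-algebra homomorphism $T_C\to\tilde L$, which sends each
$a\in Y$ into $c_a(1+\cM)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{emb}]
We first show that the conclusion holds if every finite $G$-stable set $Y$
is realizable. For $a\in E$, choose a finite Galois extension $N_a|L$ such
that $G_{N_a}$ fixes $a$. An equivariant image $sa$ must lie in $N_a$, so
it is given by finitely many coordinates in $L$. We require that $s$ be a
$C$-algebra homomorphism, that $\rv sa=\theta(\rv a)$, and that
$s(ga)=g(sa)$ for the finitely many cosets $gG_{N_a}$. These are $|E|$
first order conditions on the coordinates. They are finitely satisfiable
by assumption, so they are satisfiable by saturation.

The field $E$ is algebraic over the fixed field $E^G$. So $E^G$ contains a
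family $\mathcal T$ consisting of lifts of a $\Q$-basis of $vE/vC$ and of
a transcendence basis of $Ev|Cv$. The algebraic closure $C_0$ of
$C(\mathcal T)$ is $G$-stable and has no transcendence defect over $C$
\cite[Corollary 2.4]{K1}. By Lemma~\ref{e1} and the first paragraph, $C_0$
embeds as required.

The extension $E|C_0$ is immediate, and it has a transcendence basis in
$E^G$. Well-ordering this basis, we write $E$ as the union of a continuous
chain of $G$-stable algebraically closed fields $C_\nu$, where each
$C_{\nu+1}|C_\nu$ has transcendence degree $1$. Once $C_\nu$ is embedded,
we identify it with its image. Then Lemma~\ref{e2} and the first paragraph
extend the embedding to $C_{\nu+1}$. At limits we take unions.
\end{proof}

\section{The model theory of semitame fields}
\subsection{Proof of the main theorem}
a): If $K\equiv_AL$, then suitable ultrapowers of $K$ and $L$ are
isomorphic over $A$. Extend the isomorphism to their algebraic closures
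and use it to identify the two copies of $\tilde A$. By Section~\ref{mt},
$\cS_A(K)\equiv\cS_A(L)$.

For the converse we may assume that $A$ is countable. By
Section~\ref{mt}, we may also assume that $K$ and $L$ are
$\aleph_1$-saturated and that there is an isomorphism
$(\pi,\theta):\cS_A(K)\to\cS_A(L)$. Identify $G_K$ and $G_L$ through
$\pi$, and call this group $G$. Consider the equivariant isomorphisms of
valued fields $C\to C'$ over $\tilde A$ which induce $\theta$ on $\RV(C)$,
where $C\subseteq\tilde K$ and $C'\subseteq\tilde L$ are countable,
algebraically closed and $G$-stable. The identity of $\tilde A$ is one of
them.

Given such an isomorphism and $a\in K$, let $E$ be the algebraic closure
of $C(a)$ in $\tilde K$. Condition (\ref{R}) holds because $(\pi,\theta)$
preserves (S4). So by Theorem~\ref{emb}, the isomorphism extends to $E$.
The same holds with $K$ and $L$ interchanged. Restricting to the fixed
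fields of $G$, we obtain a back and forth system between $K$ and $L$ over
$A$. Hence $K\equiv_AL$.

\sn
b): Apply a) with $A=K$. The added predicates are definable from the
elements of $\cS(K)$, and conversely. The identification of $\tilde K$ is
immaterial, since every element of $G_K$ extends to an element of $G_L$.
This proves the first assertion.

If $\cS(K)\prec_\exists\cS(L)$, then $\cS(L)$ embeds over $\cS(K)$ in
$\cS(K^*)$ for a sufficiently saturated ultrapower $K^*$ of $K$. A Galois
group of order $n$ in the $n$-th sort is mapped injectively to one of
order $\leq n$, hence bijectively. So the embedding yields a continuous
homomorphism $G_{K^*}\to G_L$ over $G_K$. Through it, $G_{K^*}$ acts on
$\tilde L$. The embedding also yields an equivariant embedding of
$\RV(\tilde L)$ which satisfies (\ref{R}). We apply Theorem~\ref{emb} to
the field $K^*$, with $C=\tilde K$ and $E=\tilde L$. It embeds $L$ in
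$K^*$ over $K$, so $K\prec_\exists L$. \qed

\subsection{Tame fields}
\begin{proof}[Proof of Theorem~\ref{tame}]
The conditions are necessary because $vK$ and $R_B(K)$ are interpretable
in $K$ over $A$. Now assume that they hold.

For Galois extensions $B'\subseteq B$ of $A$, the ring $R_{B'}(K)$ is the
fixed ring of $\Gal(B|B')$ in $R_B(K)$, since $Kv$ is perfect. So the
many-sorted structures $(R_B(K))_B$ and $(R_B(L))_B$, with their inclusion
maps, are elementarily equivalent. Passing to ultrapowers, we may assume
that they are isomorphic, that there is an isomorphism $\rho:vK\to vL$
over $vA$, and that $K$ and $L$ are $\aleph_1$-saturated. We extend $\rho$
to the divisible hulls.

The maximal ideals of $\bigcup_BR_B(K)$ correspond $G_A$-equivariantly to
those of $K\otimes_AA\sep$. Choose one of them, and take its image under
the isomorphism. The two ideals define composita $K'=K.A\sep$ and
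$L'=L.A\sep$, which contain $\tilde A$. Their common stabilizer
$H\subseteq G_A$ equals both $\Gal(K'|K)$ and $\Gal(L'|L)$. We also obtain
an $H$-equivariant isomorphism $\sigma:K'v\to L'v$ which respects the
residues of the elements integral over $\cO_A$. Hence $K'$ and $L'$ induce
the same valuation on $\tilde A$, and $\sigma$ is the identity on
$\tilde Av$.

Put $U=(K'v)^\times\RV(\tilde A)$. Together, $\sigma$ and the identity of
$\RV(\tilde A)$ define an injective $H$-equivariant homomorphism
$\theta_0:U\to\RV(L')$. The action of $H$ on $U$ is faithful. Indeed, an
element acting trivially lies in $P_A$ and in the inertia group of the
tame extension $K'|K$. In residue characteristic $0$ the former is
trivial. In residue characteristic $p$ it is pro-$p$, while the latter has
order prime to $p$.

By Lemma~\ref{rv}, $\theta_0$ maps $U\cap\RV(K)$ into $\RV(L)$. The values
of this subgroup form the pure subgroup $vK\cap v\tilde A$ of $vK$. So
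Lemma~\ref{split} gives an isomorphism $\RV(K)\to\RV(L)$ which induces
$\rho$ and agrees with $\theta_0$ on $U\cap\RV(K)$. The two maps combine
to a homomorphism on $U\cdot\RV(K)\subseteq\RV(K')$. We combine it further
with an extension of $\sigma$ to $\tilde Kv$. By the second case of
Lemma~\ref{split}, it then extends to an isomorphism
$\theta:\RV(\tilde K)\to\RV(\tilde L)$.

As $P_K$ and $P_L$ are trivial, Lemma~\ref{rv} shows that
$\pi(g)=\theta g\theta^{-1}$ defines an isomorphism $G_K\to G_L$. The
images of $g$ and $\pi(g)$ in $H$ act in the same way on $\theta U$, so
they are equal. Finally, in a tame field (S4) just says that $\tau\ne1$
and $v\xi\geq0$. Thus $\cS_A(K)\simeq\cS_A(L)$, and Theorem~\ref{main}
applies.
\end{proof}

By a \textbf{residual condition} on polynomials $f$, $s_1,\dots,s_r$,
$h_1,\dots,h_m$ of given degrees we mean a statement of the following
form:
\begin{quote}
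$f$ is monic and separable, the $s_i$ define automorphisms of $K[X]/(f)$,
the $h_j$ define elements integral over $\cO_K$, and a given sentence
holds in the product of the residue fields of $K[X]/(f)$, with these
automorphisms and the residues of the $h_j$ named.
\end{quote}

\begin{corollary}\label{qe}
Modulo the theory of tame fields, every formula is equivalent to a Boolean
combination of quantifier free formulas, formulas of ordered groups
applied to the values of terms, and residual conditions on polynomials
whose coefficients are terms. Here terms are taken in the language of
fields.
\end{corollary}
\begin{proof}
Two tuples in tame fields that satisfy the same formulas of these kinds
generate isomorphic valued fields. Over these, the side conditions of
Theorem~\ref{tame} hold. So the tuples have the same type, and the
assertion follows by compactness.
\end{proof}

\subsection{Wildly free fields}
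Call a perfect henselian field $K$ of characteristic $p>0$ \textbf{wildly
free} if the following hold for every finite Galois extension $N|K$:
\begin{itemize}
\item[(WF1)] for all $\tau\neq1$ in $\Gal(N|K)$ and $\gamma>0$ in $vK$,
there is $b\in N^\times$ with $\delta_\tau(b)\leq\gamma$;
\item[(WF2)] for every epimorphism $H'\to\Gal(N|K)$ of finite groups whose
kernel $Z$ is a $p$-group, the restriction map lifts to a continuous
homomorphism $\psi:G_K\to H'$ with $Z\subseteq\psi(P_K)$.
\end{itemize}
Condition (WF2) asks for a Galois extension of $K$ containing $N$, with
group $H'$, whose ramification group contains $Z$. So both conditions are
expressed by recursive axiom schemes.

\begin{theorem}\label{free}
Take wildly free fields $K$ and $L$ with a countable common valued
subfield $A$. Assume that $vK/vA$ is torsion free and that the restriction
maps $P_K\to P_A$ and $P_L\to P_A$ are onto. Then
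\[
vK\equiv_{vA}vL\ \wedge\ Kv\equiv_{Av}Lv\quad\Longrightarrow\quad
K\equiv_AL\;.
\]
In particular (take $A=\F_p$), wildly free fields with elementarily
equivalent value groups and residue fields are elementarily equivalent.
\end{theorem}
\begin{proof}
The hypotheses depend only on the theories of $K$ and $L$ over $A$. Pass
to ultrapowers and apply Lemma~\ref{split} with $U=(Kv)^\times\RV(A)$.
This allows us to assume that $\RV(K)\simeq\RV(L)$ over $\RV(A)$. By the
L\"owenheim--Skolem Theorem, applied to the two fields together with this
isomorphism, we may also assume that $K$ and $L$ are countable.

We extend the isomorphism to $\tilde Kv$ and then, by Lemma~\ref{split},
to an isomorphism $\theta:\RV(\tilde K)\to\RV(\tilde L)$. Identify the two
copies of the valued field $\tilde A$. The group $\RV(\tilde A)$ consists
of the elements having a power in $(\tilde Av)^\times\RV(A)$, so $\theta$
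restricts to an automorphism of it. By Lemma~\ref{rv} for $A^h$, we can
change the identification so that this restriction is the identity.

Through $\theta$, the group $\Delta=G_K/P_K$ is identified with $G_L/P_L$.
By our hypothesis on $P_A$, both $G_K$ and $G_L$ map onto the fibre
product of $\Delta$ and $G_{A^h}$ over $G_{A^h}/P_A$. Fix a finite normal
extension $B|A$, and let $Q_B$ be the image of this fibre product in
$\Delta\times\Aut(B|A)$. We construct an isomorphism $\pi:G_K\to G_L$ over
$Q_B$ by Iwasawa's back and forth method (cf.\ \cite[Section 24.8]{FJ}).

Suppose that $\alpha:G_K\to Q$ and $\beta:G_L\to Q$ are epimorphisms whose
kernels are open subgroups of $P_K$ and $P_L$. This holds for $Q=Q_B$.
Take an open normal subgroup $V$ of $G_K$, and put $H'=G_K/V$ and
$H=G_K/(V\ker\alpha)$. Then
\[
Q':=G_K/(V\cap\ker\alpha)=Q\times_HH'\;,
\]
and the kernel $Z$ of $H'\to H$ is a $p$-group. Choose an open normal
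subgroup $W$ of $G_L$ which lies in the kernel of $G_L\to Q\to H$ and
satisfies $W\cap P_L\subseteq\ker\beta$. Apply (WF2) to the epimorphism
$(G_L/W)\times_HH'\to G_L/W$. We obtain a homomorphism $\psi:G_L\to H'$
over $H$ with $\psi(W\cap P_L)=Z$. Hence $(\beta,\psi):G_L\to Q'$ is an
epimorphism which lifts $\beta$, and its kernel is open in $P_L$.

Both groups have only countably many open subgroups. So by alternating the
roles of $K$ and $L$ and passing to the inverse limit, we obtain $\pi$.

Since $\pi$ lies over $\Delta$, the map $\theta$ is equivariant. By
(WF1), the relation (S4) says that either $\tau\ne1$ and $v\xi>0$, or
$\tau$ acts nontrivially on $\RV(N)$ and $v\xi=0$. So $(\pi,\theta)$ is an
isomorphism $\cS(K)\to\cS(L)$. It respects the predicates attached to the
elements of $B$. As $B$ was arbitrary, $\cS_A(K)\equiv\cS_A(L)$, and
Theorem~\ref{main} applies.
\end{proof}

For a henselian field $N$ of characteristic $p$ and $a\in N$, let
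$\chi_a:G_N\to\F_p$ be the character defined by $X^p-X-a$. A tame Galois
extension of degree $p$ is unramified. Therefore
\begin{equation}\label{AS}
\chi_a|_{P_N}=0\quad\Longleftrightarrow\quad
a=y^p-y+o\ \mbox{ for some }y\in N,\ o\in\cO_N\;.
\end{equation}
For finite $k$, the next lemma reflects Koch's description \cite{Ko} of
the absolute Galois group of $k((t))$.

\begin{lemma}\label{laurent}
If $k$ is perfect of characteristic $p$, then $k((t))\perf$ is wildly
free.
\end{lemma}
\begin{proof}
(WF1) holds because $\delta_\tau(b^{1/p})=\delta_\tau(b)/p$ and the value
group is archimedean. Passing to the perfect hull changes neither $G_K$
nor $P_K$, so we may check (WF2) for $K=k((t))$. Put $H=\Gal(N|K)$. By
induction on $|Z|$, we may assume that $Z$ is a minimal normal subgroup of
$H'$, hence a simple $\F_p[H]$-module.

The $p$-cohomological dimension of $G_K$ is at most $1$, so some lift
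$\psi_0$ exists. For every lift $\psi$, the group $\psi(P_N)$ is a
submodule of $Z$. Thus we are done unless $\psi_0$ is trivial on $P_N$. In
that case it suffices to multiply $\psi_0$ by a cocycle $G_K\to Z$ which
is nontrivial on $P_N$. We construct such a cocycle.

Let $b$ generate a normal basis of $N|K$, and put $a=t^{1-pm}b^p$. We
claim that for large $m$, the characters $\chi_{\tau a}|_{P_N}$,
$\tau\in H$, are linearly independent over $\F_p$. A nontrivial linear
combination of them is $\chi_{a'}|_{P_N}$ with $a'=t^{1-pm}b'^{\,p}$,
where $b'$ lies in a finite subset of $N^\times$ that is independent of
$m$. If it vanishes, then $a'=y^p-y+o$ as in (\ref{AS}). We normalize
$vt=1$. For large $m$ we then have $vy=va'/p=-m+O(1)$. Write $N=k'((s))$
and differentiate with respect to $s$:
\[
t^{-pm}b'^{\,p}\,\frac{dt}{ds}=-\frac{dy}{ds}+\frac{do}{ds}\;.
\]
Here $dt/ds\ne0$ since $N|K$ is separable. The left hand side has value
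$-pm+O(1)$, and the right hand side has value at least $-m+O(1)$. This is
impossible for large $m$, which proves the claim.

By Shapiro's Lemma, $\chi_a$ corresponds to a class in
$H^1(G_K,\F_p[H])$. Its restriction to $G_N$ has the $\chi_{\tau a}$ as
components, so it maps $P_N$ onto $\F_p[H]$. Composing a representing
cocycle with an epimorphism of modules $\F_p[H]\to Z$ gives the required
cocycle.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{dec}]
a): Let $A=\F_p(t)\perf$, with the $t$-adic valuation. The absolute
ramification field of $\F_p(t)$ is the union of the fields $\F_q(s)^h$,
where $q$ is a power of $p$ and $s^m=t$ with $p\nmid m$. Hence every
nonzero character $P_A\to\F_p$ is the restriction of some $\chi_f$, where
\begin{equation}\label{f}
f=\sum_{i>0,\ p\nmid i}a_is^{-i}\ne0\qquad(a_i\in\F_q)
\end{equation}
is a finite sum. Let $\mathbf T_k$ be the theory of valued fields $K$ with
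a constant $t$ which states:
\begin{itemize}
\item[(1)] $K$ is wildly free of characteristic $p$;
\item[(2)] $Kv\equiv k$ and $(vK,vt)\equiv(\Z[1/p],1)$;
\item[(3)] for all $q$, $m$, $s$ and $f$ as in (\ref{f}), there is no $y$
in $K.\F_q(s)$ with $v(f-y^p+y)\geq0$.
\end{itemize}

The field $k((t))\perf$ satisfies (1) by Lemma~\ref{laurent}, and it
satisfies (2). In $k.\F_q((s))$ the value of $f$ is negative and not
divisible by $p$, so $\chi_f$ is nontrivial on the ramification group. By
(\ref{AS}), applied to the perfect hull, (3) holds too.

Every model $K$ of $\mathbf T_k$ contains $A$, and $vK/vA$ is torsion free
by (2). By (3) and (\ref{AS}), no nonzero character $P_A\to\F_p$ vanishes
on the image of $P_K$. As $P_A$ is a pro-$p$ group, $P_K\to P_A$ is onto.
Further, $Av=\F_p$, and every element of $vA$ is definable from $vt$. So
Theorem~\ref{free} shows that $\mathbf T_k$ is complete. This proves the
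first assertion.

The schemes (1) and (3) are recursive. The ordered group $(\Z[1/p],1)$ is
decidable (see \cite{RZ} and \cite{Ka2}). So if $k$ is decidable, then
$\mathbf T_k$ is complete and recursively axiomatized, hence decidable.

\sn
b): Kartas \cite{Ka1} proved the following transfer theorem (see also
\cite[Section 4]{K3}). If $\F_p((t))\perf$ is decidable in the language of
valued fields with a constant for $t$, then the valued fields
$\Q_p(p\perf)$ and $\Q_p(\zeta_{p^\infty})$ are decidable. If
$\tilde\F_p((t))\perf$ is decidable in that language, then the valued
field $\Q_p^{\rm ab}$ is decidable. Both hypotheses hold by a).
\end{proof}

\end{document}
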